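\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Zmax}{\mathcal{Z}_{\mathrm{max}}}
\newcommand{\Tcan}{T_{\mathrm{can}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\title{Computing JSJ decompositions of relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that computes a JSJ decomposition over elementary subgroups
of any finitely generated relatively hyperbolic group, from a finite relative
presentation and a solution to the word problem. The group may have torsion,
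need not be one-ended, and may have arbitrary peripheral subgroups. We also
determine what more must be known about the peripheral subgroups in order to
compute the JSJ decomposition over virtually cyclic subgroups, and to decide
whether the group splits. The latter answers a question of Dahmani and Touikan.
The algorithm applies linear programming to length functions of actions on
trees, and uses neither the topology of the boundary nor Makanin's algorithm.
\end{abstract}

\section{Introduction}

A JSJ decomposition is a graph of groups that encodes the splittings of a group
over a chosen family of subgroups. Following work of Sela~\cite{sela},
Bowditch~\cite{bowditch} constructed a canonical such decomposition for every
one-ended hyperbolic group. Guirardel and Levitt~\cite{gl11,gl15,gl17} did the
same for relatively hyperbolic groups, with no restriction on the peripheral
subgroups. These decompositions are a key step in the known solutions to the
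isomorphism problem, so one would like to compute them.

For hyperbolic groups this is possible. Dahmani and Guirardel~\cite{dg11} used
equations to compute a decomposition over maximal virtually cyclic subgroups
with infinite centre. Barrett~\cite{barrett} computed Bowditch's decomposition
by detecting cut points and cut pairs in the boundary. He proposed extending his
result to groups that are hyperbolic relative to virtually nilpotent subgroups,
the obstacle being a connectivity condition that was available only for abelian
peripheral subgroups~\cite{dgr08a}.

In the relative setting, Dahmani and Groves~\cite{dgr08b} treated toral
relatively hyperbolic groups. The most general earlier result that we know of is
due to Dahmani and Touikan~\cite[Theorem 1.4]{dt}, and rests on Touikan's
algorithm~\cite{touikan}. It computes the canonical decomposition of a one-ended
relatively hyperbolic group that is virtually torsion-free. The peripheral
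subgroups must lie in a class in which one can solve the conjugacy and
generation problems, list the torsion, and find finite presentations of finitely
generated subgroups. We remove all of these hypotheses, apart from one use of
the generation problem that cannot be avoided.

Let $\Gamma$ be a finitely generated group, hyperbolic relative to finitely
generated subgroups $\cP=\{P_1,\dots,P_n\}$. We say that $(\Gamma,\cP)$ is
\emph{effectively given} if we have a finite generating set $S$, subsets
$S_i\subset S$ generating $P_i$, a finite set $R$ of relators that together with
the relations of the $P_i$ present $\Gamma$, and a solution to the word problem
in $\Gamma$. Such a set $R$ always exists~\cite{osin}, even if $\Gamma$ is not
finitely presented.

A subgroup is \emph{parabolic} if it is conjugate into some $P_i$,
\emph{loxodromic} if it is two-ended and not parabolic, and \emph{elementary} if
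it is finite, parabolic or loxodromic. Let $\cA$ be a family of elementary
subgroups that is closed under conjugation and taking subgroups. We call $\cA$
\emph{admissible} if its loxodromic members are all of the loxodromic subgroups,
or precisely those with infinite centre, or none. A \emph{test} for $\cA$ is an
algorithm that decides whether a finitely generated subgroup, known to be finite
or parabolic, lies in $\cA$.

\begin{thm}\label{thm:main}
There is an algorithm that, from an effectively given relatively hyperbolic
group $(\Gamma,\cP)$ and a finite collection $\cH$ of finitely generated
subgroups, computes the following decompositions of $\Gamma$ relative to
$\cP\cup\cH$.
\begin{enumerate}
\item A JSJ decomposition over elementary subgroups. Suppose that $\Gamma$ is
non-elementary and one-ended relative to $\cP\cup\cH$, and that each $P_i$ is
infinite. Then the output can be taken to be the canonical decomposition, with
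some redundant terminal vertices attached whose vertex and edge groups both
equal a conjugate of some $P_i$.
\item A JSJ decomposition over any admissible family for which a test is
supplied. Examples of admissible families are the finite subgroups, the
virtually cyclic subgroups, and the virtually cyclic subgroups that are finite
or have infinite centre.
\item If $\Gamma$ is one-ended relative to $\cP\cup\cH$, a $\Zmax$-JSJ
decomposition, whose edge groups are maximal among loxodromic subgroups with
infinite centre (see section~\ref{sec:zmax}).
\end{enumerate}
\end{thm}

The vertex and edge groups are returned as subgroups of $\Gamma$ with finite
generating sets. One cannot ask for finite presentations in this generality, but
they can be found whenever finitely generated subgroups of the $P_i$ can be
effectively presented (Lemma~\ref{lem:enumerate}). When $\cP$ and $\cH$ are
empty we recover the three decompositions in the main theorem of~\cite{barrett}.

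Call $\Gamma$ \emph{rigid} if it has no non-trivial splitting over an elementary
subgroup relative to $\cP\cup\cH$. The \emph{generation problem} in a group asks
whether a given finite subset generates the group.

\begin{cor}\label{cor:rigid}
There is a procedure, with the input of Theorem~\ref{thm:main}, that terminates
if and only if $\Gamma$ is rigid. Given also a solution to the generation
problem in each $P_i$, one can decide whether $\Gamma$ is rigid, and can delete
the redundant vertices in Theorem~\ref{thm:main}(1).
\end{cor}

This answers~\cite[Question 1.9]{dt}, which asks for such an algorithm in the
presence of torsion. Tests for the three families named above and solutions to
the generation problem exist in virtually polycyclic groups~\cite{bcrs}. In
particular the case proposed by Barrett is covered in full.

One might hope to do without the extra input, or even to compute the JSJ
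decomposition over virtually cyclic subgroups of every one-ended finitely
presented group with solvable word problem. Neither is possible.

\begin{thm}\label{thm:sharp}
Let $P$ be a finitely presented group, and consider finitely presented groups
$\Gamma$ that are hyperbolic relative to $\cP=\{P\}$.
\begin{enumerate}
\item If the decomposition of Theorem~\ref{thm:main}(1) can be computed without
being given a solution to the word problem, then $P$ has solvable word problem.
\item Suppose that $P$ has solvable word problem, and that $\Gamma$ is
effectively given and $\cH$ is empty. If rigidity is decidable, then $P$ has
solvable generation problem. Let $\cA$ be the family of finite or of virtually
cyclic subgroups, with $P\notin\cA$. If JSJ decompositions over $\cA$ are
computable, then one can decide which finitely generated subgroups of $P$ lie in
$\cA$.
\item For a suitable $P$ there is a computable sequence of effectively given,
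one-ended such groups for which it is undecidable whether the group splits over
a virtually cyclic subgroup. Their JSJ decompositions over virtually cyclic
subgroups cannot be computed.
\end{enumerate}
\end{thm}

The difficulty in computing a JSJ decomposition is to certify that a group does
not split. We use the compactness of the space of projectivised small actions on
$\R$-trees, due to Culler and Morgan~\cite{cm} and Paulin~\cite{paulin}. The
length functions of actions with elementary arc stabilisers are the solutions to
a recursively enumerable list of piecewise linear inequalities. If $\Gamma$ is
rigid then, by Rips theory, there is no normalised solution. Some finite part of
the list is then already inconsistent, and linear programming finds it.
Compactness is used in a similar way, though not algorithmically, to show that
the fixed point property for $\R$-trees is open among marked
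groups~\cite{stalder}.

As in~\cite{barrett}, we first find a maximal splitting and then collapse the
edges that are not universally elliptic. Barrett identifies these edges by
recognising circular boundaries. We instead show that if any splitting crosses a
given edge then one does so with bounded intersection numbers. The existence of
the latter can be refuted by a second compactness argument.

In section~\ref{sec:cusped} we show how to recognise elementary subgroups.
Section~\ref{sec:rigidity} contains the certificate of rigidity, which we use in
section~\ref{sec:maximal} to find maximal splittings. In section~\ref{sec:edges}
we decide which of their edges are universally elliptic. We prove
Theorem~\ref{thm:main} and Corollary~\ref{cor:rigid} in section~\ref{sec:jsj},
and Theorem~\ref{thm:sharp} in section~\ref{sec:undecidable}. Since the
algorithm terminates by compactness, we obtain no bound on its running time.

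\section{The cusped space and elementary subgroups}\label{sec:cusped}

\subsection{The cusped space}

The \emph{cusped space} $X$ of~\cite{gm} is obtained from the Cayley graph of
$(\Gamma,S)$ by adding vertices $(g,i,k)$ for $g\in\Gamma$, $1\le i\le n$ and
$k\ge1$. We call $k$ the height and put $(g,i,0)=g$. The vertex $(g,i,k)$ is
joined to $(g,i,k+1)$. For $k\geq1$ it is also joined to $(gp,i,k)$ whenever
$1\ne p\in P_i$ has length at most $2^k$ in the generators $S_i$. Thus a
combinatorial horoball is attached along each coset $gP_i$. The graph $X$ is
locally finite, and its balls can be constructed using the solution to the word
problem. It is hyperbolic if and only if $\Gamma$ is hyperbolic relative to
$\cP$. We say that it is $\delta$-hyperbolic if all quadruples of vertices
satisfy
\[
d(w,x)+d(y,z)\le\max\{d(w,y)+d(x,z),\ d(w,z)+d(x,y)\}+2\delta .
\]
For finitely presented groups the next lemma follows from~\cite{dahmani,dg13}.

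\begin{lem}\label{lem:delta}
There is a procedure that takes an effectively given pair $(\Gamma,\cP)$, not
assumed to be relatively hyperbolic, and terminates if and only if $X$ is
hyperbolic. In that case it returns a hyperbolicity constant.
\end{lem}

\begin{proof}
Gromov's local-to-global theorem (see~\cite[Theorem A.1]{coulon}) gives an
absolute constant $A$ with the following property. Let $\delta\ge1$. If the
fundamental group of a connected graph is normally generated by loops of length
at most $\delta$, and the inequality above holds in every ball of radius
$A\delta$, then the graph is $A\delta$-hyperbolic.

Combinatorial horoballs are hyperbolic with an absolute constant, and their
fundamental groups are normally generated by loops of length at most
$5$~\cite[Proposition 3.7, Theorem 3.8]{gm}. So $\pi_1X$ is normally generated
by such loops and the translates of the relators in $R$. For all $\delta$ above
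a computable threshold, it therefore remains only to check the balls of radius
$A\delta$ about vertices of height at most $3A\delta$. There are finitely many
orbits of these. Run this check for each $\delta$ in turn.
\end{proof}

From now on $X$ is $\delta$-hyperbolic with $\delta$ known, and $|g|$ denotes
$d(1,g)$ in $X$. Finite members of $\cP$ do not affect the elementary subgroups
or the splittings of $\Gamma$, and we discard them when quoting theorems that
exclude them.

\subsection{Recognising elementary subgroups}

We use the following standard facts~\cite{osin,osinel}, \cite[\S2]{dg18}. An
element generates a loxodromic subgroup if and only if it is a loxodromic
isometry of $X$. Every non-elementary subgroup contains two loxodromic elements
with no common fixed point in $\partial X$. The family $\cP$ is almost
malnormal, and every infinite elementary subgroup lies in a unique maximal
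elementary subgroup. Finally, if $E_1,\dots,E_m$ are pairwise non-conjugate
maximal loxodromic subgroups, then $\Gamma$ is hyperbolic relative to
$\cP\cup\{E_1,\dots,E_m\}$.

Suppose that vertices $x_0,x_1,\dots$ satisfy
\[
d(x_{j-1},x_{j+1})\ge\max\{d(x_{j-1},x_j),d(x_j,x_{j+1})\}+2\delta+1
\]
for all $j\geq1$. Applying hyperbolicity inductively to
$x_0,x_{j-1},x_j,x_{j+1}$ shows that $d(x_0,x_j)\ge j$. In particular, if
\begin{equation}\label{eq:lox}
|c^2|\ge|c|+2\delta+1
\end{equation}
then $|c^j|\ge|j|$ for all $j$, and $c$ is loxodromic. Conversely, all large
powers of a loxodromic element satisfy~\eqref{eq:lox}.

\begin{defn}
A pair $(a,b)$ of elements of $\Gamma$ is a \emph{Schottky pair} if
$|x^{-1}y|\ge\max\{|x|,|y|\}+2\delta+1$ whenever $x$ and $y$ are two different
letters among $a,a^{-1},b,b^{-1}$.
\end{defn}

This condition is decidable. By the same estimate, a Schottky pair freely
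generates a group all of whose non-trivial elements are loxodromic. Conversely,
large powers of two loxodromic elements with no common fixed point form a
Schottky pair, since their lengths tend to infinity while the relevant Gromov
products stay bounded. So a subgroup is non-elementary if and only if it
contains a Schottky pair.

\begin{lem}\label{lem:type}
There is an algorithm that decides whether a finitely generated subgroup
$H\le\Gamma$ is (i) finite or parabolic, (ii) loxodromic, or (iii)
non-elementary. In case (ii) it finds a cyclic subgroup of $H$ together with a
finite bound on its index, solves the membership problem for $H$, presents $H$,
and decides whether $H$ has infinite centre.
\end{lem}

\begin{proof}
Search in parallel for the following certificates. For (i), a multiplication
table for $H$, or a conjugation of its generators into some $P_i$. For (iii), a
Schottky pair in $H$. For (ii), an element $c\in H$ satisfying~\eqref{eq:lox}
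and a finite set $F$ with $1\in F\subset H$ and $Fs\subset\langle c\rangle F$
for every generator or inverse generator $s$. One of these searches succeeds.

In case (ii) we have $H=\langle c\rangle F$. An identity $g=c^jf$ forces
$|j|\le|gf^{-1}|$, so membership in $H$ is decidable. We can likewise reduce $F$
to a transversal, and the identities $fs=c^jf'$ then present $H$. The subgroup
generated by $c^{|F|!}$ is normal in $H$, and $H$ has infinite centre if and
only if this element is central.
\end{proof}

\subsection{Trees}

Actions on simplicial trees have no inversions, and edges have length one. We do
not require actions to be minimal. A \emph{splitting} will mean an action of
$\Gamma$ on a simplicial tree with elementary edge stabilisers in which each
$P_i$ is \emph{elliptic}, that is, fixes a point. It is \emph{trivial} if
$\Gamma$ is elliptic. It has \emph{finite type} if the quotient graph is finite
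and the edge groups are finitely generated; the vertex groups are then finitely
generated too. We write $\Gamma_v$ and $\Gamma_e$ for stabilisers, and call an
edge loxodromic if its stabiliser is.

A two-ended group acting on a simplicial tree is either elliptic or acts
cocompactly on a unique line, its \emph{axis}. In the second case we call it
\emph{hyperbolic}. We shall often use Serre's lemma~\cite[I.6.5]{serre}, which
also holds for $\R$-trees: a finitely generated group is elliptic if its
generators and their pairwise products are.

An \emph{$\cA$-splitting} is a splitting with edge groups in $\cA$. A subgroup
is \emph{universally elliptic} over $\cA$ if it is elliptic in every
$\cA$-splitting, and a splitting is universally elliptic if its edge groups are.
One splitting \emph{dominates} another if its vertex groups are elliptic in the
other. A \emph{JSJ decomposition} over $\cA$ is a universally elliptic
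$\cA$-splitting that dominates all other such splittings~\cite{gl17}.

\begin{lem}\label{lem:removeH}
Given $\cH$, one can compute maximal loxodromic subgroups $E_1,\dots,E_m$ such
that $\Gamma$ is hyperbolic relative to $\cP'=\cP\cup\{E_1,\dots,E_m\}$ and the
following holds. In an action of $\Gamma$ on an $\R$-tree in which the $P_i$ are
elliptic, the members of $\cH$ are all elliptic if and only if the $E_j$ are.
\end{lem}

\begin{proof}
By Serre's lemma we may replace $\cH$ by finitely many cyclic groups
$\langle h\rangle$. Discard those that are finite or parabolic. Now search for
loxodromic subgroups $E_j$ such that each $h$ is conjugate into some $E_j$, each
$E_j$ contains some $h$, and the procedure of Lemma~\ref{lem:delta} terminates
on $(\Gamma,\cP')$. These exist by the facts recalled above, and are maximal by
almost malnormality. A group acting on an $\R$-tree is elliptic as soon as a
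subgroup of finite index is.
\end{proof}

The pair $(\Gamma,\cP')$ is effectively given and has the same elementary
subgroups as $(\Gamma,\cP)$. An admissible family remains admissible, and a test
for it extends to subgroups of the $E_j$ by Lemma~\ref{lem:type}. The generation
and membership problems for the $E_j$ are solvable by the same lemma. We may
therefore assume from now on that $\cH$ is empty.

\section{Detecting rigidity}\label{sec:rigidity}

Throughout this section $H$ is a subgroup of $\Gamma$ with a finite symmetric
generating set $\Sigma$ containing $1$.

\subsection{Length functions}

\begin{defn}
An \emph{elementary $H$-tree} is an $\R$-tree with an isometric action of $H$ in
which the pointwise stabiliser of each non-degenerate arc is elementary, and
each parabolic element of $H$ is elliptic.
\end{defn}

Finite subgroups and finitely generated parabolic subgroups of $H$ are elliptic
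in such a tree. The following is a form of the commutator argument
of~\cite{cm,paulin}.

\begin{lem}\label{lem:overlap}
If $(a,b)$ is a Schottky pair in $H$, and $z$ and $z'$ are points of an
elementary $H$-tree, then
\begin{equation}\label{eq:overlap}
d(z,z')\le8\max\{d(z,az),\,d(z,bz),\,d(z',az'),\,d(z',bz')\}.
\end{equation}
\end{lem}

\begin{proof}
Let $\mu$ be the maximum, identify $[z,z']$ with $[0,D]$, and suppose that
$D>8\mu$. Each $x\in\{a^{\pm1},b^{\pm1}\}$ moves both end points by at most
$\mu$. It therefore maps $[\mu,D-\mu]$ into $[0,D]$ by a translation through
some $\tau_x$, where $|\tau_x|\le\mu$ and $\tau_{x^{-1}}=-\tau_x$. Hence
$aba^{-1}b^{-1}$ and $a^{-1}bab^{-1}$ both fix the arc $[4\mu,D-4\mu]$. They do
not commute in the free group $\langle a,b\rangle$, so they generate a
non-elementary subgroup. This is a contradiction.
\end{proof}

A base point $y$ in an $H$-tree $Y$ defines a \emph{length function}
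$L(g)=d(y,gy)$. It determines the translation length
$\ell_Y(g)=\max\{0,L(g^2)-L(g)\}$. For $\theta\in[0,1]$ let $y(g,\theta)$ be the
point of $[y,gy]$ at distance $\theta L(g)$ from $y$. For any point $w$,
\begin{equation}\label{eq:distance}
d(y(g,\theta),w)=\max\{d(y,w)-\theta L(g),\ d(gy,w)-(1-\theta)L(g)\}.
\end{equation}
Applying this twice expresses the distance between translates of two such points
as an explicit piecewise linear function of finitely many values of $L$.

Put $(g\cdot h)=\frac12(L(g)+L(h)-L(g^{-1}h))$, and consider the following
conditions on a function $L\colon H\to\R$.
\begin{itemize}
\item[(L1)] $L(1)=0$, $L(g)=L(g^{-1})$ and
$(g\cdot h)\ge\min\{(g\cdot k),(h\cdot k)\}$ for all $g,h,k\in H$.
\item[(L2)] $L(g^2)\le L(g)$ for every parabolic $g\in H$.
\item[(L3)] Inequality~\eqref{eq:overlap}, written in terms of $L$ by means
of~\eqref{eq:distance}, holds for $z=y(g,\theta)$ and $z'=y(g,\theta')$. Here
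$(a,b)$ ranges over the Schottky pairs in $H$, $g$ over $H$, and
$\theta,\theta'$ over the rational numbers in $[0,1]$.
\end{itemize}
This is a recursively enumerable list of closed piecewise linear conditions.
Each has rational coefficients and involves finitely many values of $L$.

\begin{lem}\label{lem:length}
A function satisfies (L1)--(L3) if and only if it is the length function of an
elementary $H$-tree. If in addition all the numbers $(g\cdot h)$ are integers,
and $L(g)$ is even whenever $L(g^2)\le L(g)$, then the tree can be taken to be
simplicial, with the base point a vertex.
\end{lem}

\begin{proof}
The conditions are necessary by Lemma~\ref{lem:overlap}. Conversely, Chiswell's
theorem~\cite[Theorem 2.4.6]{chiswell} says that a function satisfying (L1) is
the length function of an action on an $\R$-tree that is the union of the
segments $[y,gy]$. It also says that this tree is simplicial if the
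$(g\cdot h)$ are integers. The parity condition excludes inversions.

Parabolic elements are elliptic by (L2). Any non-degenerate arc contains two
distinct points $y(g,\theta)$ and $y(g,\theta')$ with $\theta$ and $\theta'$
rational. By (L3) its stabiliser contains no Schottky pair, and so is
elementary.
\end{proof}

\subsection{The certificate}

For a simplicial $H$-tree $Y$ let
$\lambda(Y)=\min_{y}\max_{s\in\Sigma}d(y,sy)$, where $y$ ranges over all points
of $Y$. A maximum over the empty set is taken to be $0$.

\begin{prop}\label{prop:certificate}
There is a procedure, with input $\Sigma$ and a finite subset $U\subset H$, that
has the following properties.
\begin{enumerate}
\item It terminates if $H$ is elliptic in every elementary $H$-tree in which all
elements of $U$ are elliptic.
\item If it terminates, then it returns an integer $N$ such that
$\lambda(Y)\le N\max_{u\in U}\ell_Y(u)$ for every simplicial elementary $H$-tree
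$Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Enumerate the conditions (L1)--(L3). At stage $N$, consider the first $N$ of
them together with
\begin{align}
&0\le L(g)\le|g|_\Sigma\ \text{ for all } g,
\qquad\max_{s,t\in\Sigma}L(s^{-1}t)=2,\label{eq:normal}\\
&L(u^2)-L(u)\le1/N\ \text{ for all } u\in U,\label{eq:U}
\end{align}
where $|g|_\Sigma$ is word length. All but finitely many of the unknowns $L(g)$
occur only in their own bounds. So the consistency of this system reduces to
finitely many rational linear programmes, and is decidable. Stop and return $N$
if the system is inconsistent.

Suppose that the procedure does not stop. The solution sets form a decreasing
sequence of non-empty closed subsets of the compact space
$\prod_{g}[0,|g|_\Sigma]$, so they have a common point $L$. By
Lemma~\ref{lem:length} this is the length function of an elementary $H$-tree,
and by~\eqref{eq:U} the elements of $U$ are elliptic. By~\eqref{eq:normal} there
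are $s,t\in\Sigma$ such that the segments $[y,sy]$ and $[y,ty]$ have length one
and meet only at $y$. If $H$ fixed a point, both would leave $y$ in the
direction of that point. So $H$ is not elliptic, which proves (1).

Now suppose that the procedure stops at stage $N$. Let $Y$ be a simplicial
elementary $H$-tree with $\lambda=\lambda(Y)>0$, and let $y$ realise the
minimum. Consider the symmetric set of those $s\in\Sigma$ with
$d(y,sy)=\lambda$. If all the corresponding segments $[y,sy]$ left $y$ in the
same direction, then moving $y$ slightly in that direction would decrease all of
these displacements. Hence $d(sy,ty)=2\lambda$ for some $s,t\in\Sigma$. The
function $L/\lambda$ thus satisfies (L1)--(L3) and~\eqref{eq:normal}. It must
violate~\eqref{eq:U}, so $\ell_Y(u)>\lambda/N$ for some $u\in U$.
\end{proof}

\subsection{From real trees to splittings}

To guarantee termination we need the following extension, by Guirardel and
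Levitt, of the theorem of Rips, Bestvina and Feighn~\cite{bf}.

\begin{thm}[{\cite[Theorem 9.9]{gl15}}]\label{thm:rips}
Let $G$ be hyperbolic relative to a finite family of finitely generated
subgroups. Suppose that $G$ acts on an $\R$-tree with no global fixed point,
with elementary arc stabilisers, and with the peripheral subgroups elliptic.
Then $G$ splits non-trivially over an elementary subgroup relative to the
peripheral subgroups.
\end{thm}

We shall apply this to vertex groups of splittings of finite type. Such a group
$\Gamma_v$ is relatively quasi-convex~\cite[\S3]{gl15}. It is therefore
hyperbolic relative to finitely many subgroups representing its infinite
intersections with conjugates of the $P_i$~\cite[Theorem 9.1]{hruska}. These are
finitely generated because $\Gamma_v$ is~\cite[Proposition 2.29]{osin}. A
subgroup of $\Gamma_v$ is elementary for this \emph{induced structure} if and
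only if it is elementary in $\Gamma$.

\begin{lem}\label{lem:realtosimplicial}
Let $v$ be a vertex of a splitting of finite type. Suppose that $\Gamma_v$ is
elliptic in every simplicial elementary $\Gamma_v$-tree in which the incident
edge groups are elliptic. Then the same holds without the word ``simplicial''.
\end{lem}

\begin{proof}
If $\Gamma_v$ is finite or parabolic there is nothing to prove. If it is
loxodromic then it acts on a line with finite stabilisers, so the hypothesis
forces some incident edge group to be infinite. That group has finite index in
$\Gamma_v$, and the conclusion follows. If $\Gamma_v$ is non-elementary, enlarge
its induced structure as in Lemma~\ref{lem:removeH}, with the incident edge
groups in the role of $\cH$. Then apply Theorem~\ref{thm:rips}.
\end{proof}

\section{Maximal splittings}\label{sec:maximal}

\subsection{Finding splittings}

We describe a splitting of finite type by its quotient graph with a maximal
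subtree, finite generating sets in $\Gamma$ for the vertex and edge groups, the
stable letters, and words giving the edge inclusions. The enumeration below does
not require the edge groups to be finitely presented.

\begin{lem}\label{lem:enumerate}
The descriptions of splittings of finite type can be enumerated. For each of
them one can compute finite presentations of the vertex groups relative to the
incident edge groups and conjugates of the $P_i$.
\end{lem}

\begin{proof}
Enumerate all finite data of this form. Using the word problem and
Lemma~\ref{lem:type}, keep those for which the inclusions are valid and the edge
groups are elementary. Such data define a graph of groups whose vertex and edge
groups are subgroups of $\Gamma$. Its fundamental group $\pi$ is recursively
presented and comes with a homomorphism $\rho\colon\pi\to\Gamma$ that is
injective on vertex groups.

Search for words $\psi(s)$ in the generators of $\pi$, one for each $s\in S$,
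together with derivations of the following statements:
\begin{itemize}
\item $\rho\psi(s)=s$ for $s\in S$, and $\psi\rho(x)=x$ for each generator $x$
of $\pi$;
\item $\psi(r)=1$ for $r\in R$;
\item for each $i$, some element of $\pi$ conjugates $\psi(S_i)$ into a vertex
group.
\end{itemize}
The search succeeds if the data describe a splitting. Conversely, suppose that
it succeeds. Since $\rho$ is injective on conjugates of vertex groups, $\psi$
respects all relations of $P_i$. So $\psi$ is a homomorphism inverse to $\rho$,
and each $P_i$ is elliptic.

The derivations use only finitely many relations of each vertex group. Replace
that group by the group defined by these relations, the relations of the
incident edge groups, and those of the conjugates of the $P_i$ placed there in
the third statement. The same argument shows that the new fundamental group maps
isomorphically to $\Gamma$. So the vertex groups have not changed.
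\end{proof}

\begin{defn}\label{defn:maximal}
A splitting of finite type is \emph{maximal} if the following hold.
\begin{itemize}
\item[(M1)] Each vertex group $\Gamma_v$ is elliptic in every simplicial
elementary $\Gamma_v$-tree in which the incident edge groups are elliptic.
\item[(M2)] No vertex of the tree lies on exactly one loxodromic edge.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:enumeratemaximal}
The maximal splittings can be enumerated.
\end{prop}

\begin{proof}
A vertex violates (M2) if and only if its image in the quotient graph meets just
one end of a loxodromic edge, and the vertex group equals that edge group. This
is decidable by Lemma~\ref{lem:type}. For (M1), run
Proposition~\ref{prop:certificate} with $H=\Gamma_v$ and with $U$ containing an
element of infinite order from each loxodromic incident edge group, up to
conjugacy. The other edge groups are elliptic in every elementary
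$\Gamma_v$-tree. If (M1) holds then the procedure terminates, by
Lemma~\ref{lem:realtosimplicial}. If it terminates then (M1) holds, by
Proposition~\ref{prop:certificate}(2).
\end{proof}

\subsection{Existence}

Let $\cL$ be the family of loxodromic subgroups, and $\cL^+$ the subfamily of
those with infinite centre. A splitting $T$ is \emph{adapted} if every
$\cL^+$-splitting in which the edge groups of $T$ lying in $\cL^+$ are elliptic
has all edge groups of $T$ elliptic. This notion is needed only for
decompositions over subgroups with infinite centre.

We recall the required structure theory. Consider a minimal splitting with
infinite edge groups. Two edges lie in the same \emph{cylinder} if their
stabilisers generate an elementary subgroup. The \emph{tree of cylinders} is the
incidence graph between the cylinders and the vertices that lie in at least two
cylinders. It depends only on which subgroups are
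elliptic~\cite[Theorem 1]{gl11}.

\begin{thm}[{\cite[\S\S2, 5 and Theorem 9.18]{gl17}, \cite[\S3.3]{gl15}}]
\label{thm:structure}
Let $(G,\mathcal Q)$ be a finitely generated relatively hyperbolic group.
\begin{enumerate}
\item There is a JSJ decomposition of finite type over finite subgroups.
\item Suppose that $G$ is non-elementary and one-ended relative to
$\mathcal Q$. Then a JSJ decomposition over elementary subgroups exists, and its
tree of cylinders $\Tcan$ is a minimal JSJ decomposition of finite type, called
\emph{canonical}. The stabilisers of the cylinders are distinct maximal
elementary subgroups. The other vertex groups are non-elementary, and each is
universally elliptic or \emph{quadratically hanging}. A group $Q$ of the latter
kind maps with finite kernel onto the fundamental group of a compact hyperbolic
$2$-orbifold. Up to commensurability, its boundary subgroups are precisely its
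incident edge groups and its infinite parabolic subgroups.
\item For such a group $Q$, a family of disjoint essential simple closed
geodesics in the orbifold has bounded size, and is dual to a minimal $Q$-tree
with two-ended edge groups in which the boundary subgroups are elliptic. Up to
subdivision, every minimal $Q$-tree with virtually cyclic edge groups and
elliptic boundary subgroups arises in this way.
\end{enumerate}
\end{thm}

Note that if two simple closed geodesics cross, then the group of each is
hyperbolic in the tree dual to the other.

\begin{prop}\label{prop:existence}
An adapted maximal splitting exists.
\end{prop}

\begin{proof}
Start with a JSJ decomposition over finite subgroups. Its vertex groups do not
split over finite groups relative to their parabolic subgroups. In particular,
none is loxodromic. Refine at each non-elementary vertex group $V$ using the
canonical decomposition of $V$ with its induced structure. At each quadratically
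hanging vertex group $Q$ of the result, choose a family $\Lambda_0$ of disjoint
essential simple closed geodesics, maximal subject to the dual edge groups
having infinite centre. Extend it to a maximal disjoint family $\Lambda$, and
refine using the tree dual to $\Lambda$. This gives a splitting $T$ of finite
type.

A vertex violating (M2) has loxodromic stabiliser. But each loxodromic vertex of
$T$ comes from a non-trivial minimal tree with infinite edge groups, and so lies
on at least two loxodromic edges. This proves (M2). It also proves (M1) at
loxodromic vertices, and (M1) is automatic at finite and parabolic vertices.

Any other vertex group is either universally elliptic in some $V$, or a vertex
group of the tree dual to some $\Lambda$. A tree violating (M1) could be used to
refine further. In the first case this contradicts universal ellipticity. In the
second it gives a $Q$-tree in which the boundary subgroups and the groups of
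$\Lambda$ are elliptic, but the vertex group is not. Its minimal subtree is dual
to geodesics that do not cross $\Lambda$, and which therefore belong to
$\Lambda$. So the vertex group is elliptic after all, a contradiction.

Finally, let $T'$ be an $\cL^+$-splitting in which the edge groups of $T$ lying
in $\cL^+$ are elliptic. The edge groups from the first two stages are elliptic
in $T'$, and hence so are the boundary subgroups of each $Q$. If $Q$ is not
elliptic, its minimal subtree in $T'$ is dual to geodesics whose dual edge
groups have infinite centre and which do not cross $\Lambda_0$. These belong to
$\Lambda_0$, so they do not cross $\Lambda$. Hence all edge groups of $T$ are
elliptic in $T'$.
\end{proof}

\subsection{Crossing a maximal splitting}

Let $T$ be a maximal splitting and $T'$ any splitting. An edge group of $T$ that
is not elliptic in $T'$ is loxodromic, and so has an axis in $T'$. For an edge
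$\eps$ of $T'$, let $T_\eps$ be the union of those edges $e$ of $T$ such that
$\Gamma_e$ is hyperbolic in $T'$ and its axis contains $\eps$. The next lemma
follows the idea, due to Fujiwara and Papasoglu~\cite{fp}, of finding surfaces
in a product of two trees.

\begin{lem}\label{lem:crossing}
If $T_\eps$ is non-empty, then $\Gamma_\eps$ is loxodromic and hyperbolic in
$T$, and $T_\eps$ is its axis.
\end{lem}

\begin{proof}
We first show that no vertex $v$ lies on exactly one edge $e$ of $T_\eps$.
Suppose otherwise. Let $Y$ be the $\Gamma_v$-tree obtained from $T'$ by
collapsing all edges outside $\Gamma_v\eps$. For $f\in\Gamma_ve$ let $A_f$ be
the axis of $\Gamma_f$ in $Y$. Every edge of $Y$ lies on exactly one of the
lines $A_f$, and the groups of all other edges at $v$ are elliptic in $Y$.

Form a bipartite graph $Y'$ whose vertices are the vertices of $Y$ and the
elements of $\Gamma_ve$, joining $y$ to $f$ when $y\in A_f$. Since the lines
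$A_f$ partition the edges of $Y$, this graph is a tree. Its edge stabilisers are
finite, because $\Gamma_f$ acts properly on $A_f$. Subgroups that are elliptic
in $Y$ are elliptic in $Y'$, and $\Gamma_f$ fixes the vertex $f$. By (M1),
$\Gamma_v$ fixes a vertex of $Y'$. This is not a vertex of $Y$, since $\Gamma_e$
is hyperbolic in $Y$. Therefore $\Gamma_v=\Gamma_e$. By (M2) there is another
loxodromic edge at $v$. Its stabiliser has finite index in $\Gamma_e$, so has
the same axis in $T'$. This edge also lies in $T_\eps$, a contradiction.

It follows that $T_\eps$ is a union of bi-infinite lines. The tree $T$ has
finitely many orbits of edges, and each hyperbolic edge group acts cocompactly
on its axis. So there are finitely many $\Gamma$-orbits of pairs $(e,\eps')$
with $\eps'$ on the axis of $\Gamma_e$, and $\Gamma_\eps$ acts cocompactly on
$T_\eps$. As $T_\eps$ is unbounded, $\Gamma_\eps$ is not elliptic in $T$. It is
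therefore neither finite nor parabolic, and so is loxodromic. Every line in
$T_\eps$ stays within bounded distance of the axis of $\Gamma_\eps$, and hence
equals it.
\end{proof}

\section{Detecting universally elliptic edges}\label{sec:edges}

Fix a maximal splitting $T$, and let $\cL^*$ be either $\cL$ or $\cL^+$. We
shall prove the following.

\begin{prop}\label{prop:decidecrossing}
Given a loxodromic edge $e_0$ of $T$ and a set $Z$ of orbits of loxodromic
edges, one can decide whether there is an $\cL^*$-splitting in which
$\Gamma_{e_0}$ is hyperbolic and the groups of the edges in $Z$ are elliptic.
\end{prop}

Let $k$ be the number of orbits of loxodromic edges. For one edge $e$ in each
orbit, choose $c_e\in\Gamma_e$ of infinite order. Transport these choices along
the orbits, so that every $c_e$ is defined up to conjugacy in $\Gamma_e$. By
Lemma~\ref{lem:type} we can compute an upper bound $B$ for the indices
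$[\Gamma_e:\langle c_e\rangle]$.

\subsection{Quadratic systems}

\begin{defn}
Let $v$ be a vertex of $T$ and $Y$ a simplicial elementary $\Gamma_v$-tree. The
\emph{weight} of a loxodromic edge $e$ at $v$ is $\ell_Y(c_e)$. If it is
positive, let $A_e$ be the axis of $\Gamma_e$ in $Y$. We call $Y$
\emph{quadratic} if each edge of $Y$ lies on $A_e$ for at most two edges $e$ at
$v$. When $\cL^*=\cL^+$ we also require that the stabiliser in $\Gamma_v$ of
each edge of $A_e$ be contained in $\Gamma_e$.

A \emph{quadratic system} is an equivariant choice of a quadratic tree $Y_v$ for
each vertex $v$, such that each loxodromic edge $e$ has the same weight $m(e)$
at both of its ends.
\end{defn}

The bound on the weights below is obtained as in normal surface theory, by
passing to an extreme solution of the matching equations.

\begin{lem}\label{lem:quadratic}
Let $M=(k+1)!\,(2B)^{k+1}$. The following are equivalent.
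\begin{enumerate}
\item There is a splitting as in Proposition~\ref{prop:decidecrossing}.
\item There is a quadratic system with $m(e_0)>0$ and with $m=0$ on $Z$.
\item There is such a quadratic system with all weights at most $M$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $T'$ is as in (1), and let $Y_v$ be $T'$ with the action restricted
to $\Gamma_v$. By Lemma~\ref{lem:crossing} each $T_\eps$ is empty or a line, so
has at most two edges at $v$. If $\cL^*=\cL^+$ then $\Gamma_\eps$ acts on this
line by translations, so an element of $\Gamma_\eps\cap\Gamma_v$ fixes the whole
line. This proves (2).

Now assume (2). Let $v$ range over representatives of the orbits of vertices,
and let $\sigma$ range over the $\Gamma_v$-orbits of edges of $Y_v$ that lie on
some axis $A_e$. There are finitely many such $\sigma$. Let $i(\sigma,e)$ be the
number of edges of $\sigma$ in a fundamental domain for $\langle c_e\rangle$ on
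$A_e$, or $0$ if $m(e)=0$. Since $Y_v$ is quadratic, there are at most two
$\Gamma_v$-orbits of pairs $(f,\eps)$ with $f$ an edge at $v$, $\eps\in\sigma$
and $\eps\subset A_f$. So $A_e$ contains at most two $\Gamma_e$-orbits of edges
of $\sigma$, and $i(\sigma,e)\le2B$.

Given integers $x_\sigma\ge0$, replace each edge of $\sigma$ by a path of length
$x_\sigma$, collapsing it if $x_\sigma=0$. The new trees are still elementary
and quadratic, and the weight of $e$ at $v$ becomes
$\sum_\sigma i(\sigma,e)x_\sigma$. In particular, weights that were zero remain
zero. Equality of the weights at the two ends of every loxodromic edge is a
system of $k$ homogeneous linear equations. Their coefficients are integers of
absolute value at most $2B$.

The cone of non-negative solutions contains $(1,\dots,1)$, which gives $e_0$
positive weight. Hence so does some extreme ray of the cone. An extreme ray has
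at most $k+1$ non-zero coordinates, and by Cramer's rule it contains a non-zero
integer vector with entries at most $k!\,(2B)^k$. For this vector all weights
are at most $M$, which proves (3).

Finally, we build a splitting from a quadratic system. For each edge $e=vw$ of
$T$ we identify a subtree of $Y_v$ with a subtree of $Y_w$, making the choices
equivariantly. If $e$ is not loxodromic, or if $m(e)=0$, then $\Gamma_e$ fixes a
vertex in each tree, and we identify these two vertices. If $m(e)>0$ we identify
the two axes by a $\Gamma_e$-equivariant simplicial isomorphism. Such an
isomorphism exists for the following reason. Both actions have as kernel the
maximal finite normal subgroup of $\Gamma_e$. A faithful action of $\Z$ or
$D_\infty$ on a simplicial line, without inversions, is determined by the
translation length of any one element of infinite order.

Gluing two trees along a subtree gives a tree. Since we glue in the pattern of
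the tree $T$, the result is a simplicial tree $Y$ in which each $Y_v$ embeds.
The group $\Gamma$ acts on $Y$, possibly with inversions. Each $P_i$ lies in
some $\Gamma_v$ and is elliptic in $Y_v$, so is elliptic in $Y$.

Let $\eps$ be an edge of $Y$. The vertices $v$ with $\eps\subset Y_v$ span a
subtree of $T$, whose edges are those $e$ with $\eps\subset A_e$. This subtree
has valence at most two, and is preserved by the stabiliser of $\eps$. If it is
a single vertex $v$, then the stabiliser of $\eps$ is an edge stabiliser of
$Y_v$, and so is elementary. Otherwise the stabiliser acts on a segment, ray or
line with finite edge stabilisers, because $\Gamma_e$ acts properly on $A_e$. It
is then virtually cyclic. So the barycentric subdivision of $Y$ is a splitting,
in which each $c_e$ has translation length $2m(e)$.

Collapse all edges of this splitting that lie on no $A_e$. By
Lemma~\ref{lem:crossing}, each remaining edge $\eps$ has loxodromic stabiliser
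with axis $T_\eps$. If $\cL^*=\cL^+$, an element of $\Gamma_\eps$ that fixes a
vertex of $T_\eps$ also fixes the adjacent edges of $T_\eps$, by the definition
of a quadratic tree. Thus $\Gamma_\eps$ acts on $T_\eps$ by translations, and so
has infinite centre. This proves (1).
\end{proof}

\subsection{The decision procedure}

\begin{lem}\label{lem:refute}
There is a procedure that takes a vertex $v$ and prescribed weights for the
$\Gamma_v$-orbits of loxodromic edges at $v$, and terminates if and only if no
quadratic $\Gamma_v$-tree has these weights.
\end{lem}

\begin{proof}
Let $\Sigma$ generate $\Gamma_v$, and let $U$ contain $c_e$ for one edge $e$ in
each of these orbits. By (M1) and Lemma~\ref{lem:realtosimplicial},
Proposition~\ref{prop:certificate} returns an integer $N$. Put
$D=1+N\max_em(e)$. Any tree with the prescribed weights has a vertex $y$ that is
moved at most $D$ by each element of $\Sigma$. The length function $L$ at $y$
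satisfies the following conditions.
\begin{enumerate}
\item $L(g)\in\{0,1,\dots,D|g|_\Sigma\}$ for all $g$.
\item (L1)--(L3) and the two further conditions of Lemma~\ref{lem:length} hold.
\item $\max\{0,L(c_e^2)-L(c_e)\}=m(e)$ for each $c_e\in U$.
\item For each $g\in\Gamma_v$, and any three distinct edges at $v$ of positive
weight, no edge of $[y,gy]$ lies on all three axes.
\item If $\cL^*=\cL^+$: for each $g\in\Gamma_v$, each $e$ of positive weight and
each $h\in\Gamma_v-\Gamma_e$, no edge of $[y,gy]$ lies on $A_e$ and is fixed by
$h$.
\end{enumerate}
A point $z$ lies on $A_e$ if and only if $d(z,c_ez)=m(e)$. So,
by~\eqref{eq:distance}, each instance of the last two conditions is a decidable
condition on finitely many values of $L$. The instances can be enumerated,
because membership in $\Gamma_e$ is decidable.

Conversely, by Lemma~\ref{lem:length}, a function satisfying all five conditions
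comes from a quadratic tree with the prescribed weights. The first condition
allows only finitely many values for each $L(g)$. By compactness, if there is no
such function then finitely many instances of the conditions are already
inconsistent. This is detected by exhaustive search.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decidecrossing}]
There are finitely many assignments of weights at most $M$ to the orbits of
loxodromic edges that are positive on $e_0$ and zero on $Z$. For each
assignment, run Lemma~\ref{lem:refute} at a vertex in every orbit. Answer ``no''
once every assignment has been refuted at some vertex. By
Lemma~\ref{lem:quadratic} this happens if and only if the required splitting
does not exist.

In parallel, enumerate the $\cL^*$-splittings of finite type. Membership in
their edge groups is decidable, so we can compute the translation length of each
$c_e$ by cyclic reduction in the graph of groups. Answer ``yes'' on finding a
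splitting with the required properties. If one exists then one of finite type
does: collapse all edges except the orbit of one edge on the axis of
$\Gamma_{e_0}$.
\end{proof}

\section{JSJ decompositions}\label{sec:jsj}

\subsection{Admissible families of edge groups}

By Proposition~\ref{prop:decidecrossing} we can decide whether a maximal
splitting is adapted. Propositions~\ref{prop:enumeratemaximal}
and~\ref{prop:existence} therefore allow us to compute an adapted maximal
splitting $T$. Let $\cA$ be admissible. Let $\cL^*$ now denote the family of its
loxodromic members, which is $\cL$, $\cL^+$ or empty.

\begin{prop}\label{prop:collapse}
Collapse each edge of $T$ whose stabiliser does not lie in $\cA$, or is
hyperbolic in some $\cL^*$-splitting. The result is a JSJ decomposition over
$\cA$.
\end{prop}

\begin{proof}
Suppose that an edge group of $T$ is hyperbolic in an $\cA$-splitting $T'$. By
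Lemma~\ref{lem:crossing} the edges of its axis are loxodromic. It is therefore
still hyperbolic in the $\cL^*$-splitting obtained by collapsing the
non-loxodromic edges of $T'$. So the edges of $T$ that survive are exactly those
whose stabilisers lie in $\cA$ and are universally elliptic over $\cA$.

Let $T'$ be a universally elliptic $\cA$-splitting, and suppose that some edge
group of $T$ is hyperbolic in $T'$. Then some edge group $\Gamma_e$ that lies in
$\cL^*$ is hyperbolic in $T'$. This is clear if $\cL^*=\cL$, and follows from
the previous paragraph and the fact that $T$ is adapted if $\cL^*=\cL^+$. Take
an edge $\eps$ on the axis of $\Gamma_e$. By Lemma~\ref{lem:crossing},
$\Gamma_\eps$ is hyperbolic in $T$ and its axis contains $e$. So $\Gamma_\eps$
is hyperbolic in the $\cA$-splitting obtained from $T$ by collapsing all edges
outside the orbit of $e$. This contradicts the universal ellipticity of $T'$.

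Thus all edge groups of $T$ are elliptic in $T'$, and by (M1) so are all its
vertex groups. Choose an equivariant map $T\to T'$ that sends vertices to
vertices and edges to geodesics. If an edge is not sent to a point then its
stabiliser fixes an edge of $T'$. That stabiliser lies in $\cA$ and is
universally elliptic, so the edge survives. Hence the map factors through the
collapsed tree, which therefore dominates $T'$.
\end{proof}

The edges to be collapsed can be identified using Lemma~\ref{lem:type}, the test
for $\cA$, and Proposition~\ref{prop:decidecrossing} with $Z$ empty. This proves
Theorem~\ref{thm:main}(2). No test is needed for the family of all elementary
subgroups, so it also proves the first assertion of Theorem~\ref{thm:main}(1).

\subsection{The canonical decomposition}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}(1)]
Suppose that $\Gamma$ is non-elementary and one-ended relative to $\cP$, and
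that each $P_i$ is infinite. Let $J$ be the JSJ decomposition over elementary
subgroups computed above. Search for a bipartite splitting $T$ of finite type,
with vertex set $V_0\sqcup V_1$, that has the following properties.
\begin{enumerate}
\item $T$ and $J$ dominate each other.
\item The stabilisers of vertices in $V_0$ are non-elementary.
\item The groups at the vertices of $V_1/\Gamma$ are one conjugate of each
$P_i$, together with loxodromic groups $E_1,\dots,E_m$ such that $\Gamma$ is
hyperbolic relative to $\cP\cup\{E_1,\dots,E_m\}$.
\item No vertex with loxodromic stabiliser is terminal, that is, of valence one
in $T$.
\end{enumerate}
Each property can be verified in finite time when it holds, by searching for
conjugating elements and using Lemmas~\ref{lem:delta} and~\ref{lem:type}.

Such a splitting exists. Take $\Tcan$, with $V_1$ its set of cylinders. If $P_i$
is not the stabiliser of a cylinder then it fixes a vertex in $V_0$. Attach
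there a new edge and a terminal vertex, both with group $P_i$.

Conversely, let $T$ have the four properties. Each vertex in $V_0$ is the only
fixed point of its stabiliser, so lies in the minimal subtree. Hence the minimal
subtree is obtained by deleting the terminal vertices in $V_1$, whose
stabilisers are conjugates of the $P_i$. Its edge groups are infinite by
one-endedness. By (3), distinct vertices in $V_1$ have distinct maximal
elementary stabilisers, so its cylinders are the stars of these vertices. The
minimal subtree is thus its own tree of cylinders, and by (1) it is $\Tcan$.

Terminal vertices that carry one of the groups added to $\cP$ in
Lemma~\ref{lem:removeH} can be recognised and deleted, since the generation
problem is solvable in those groups.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
By Lemma~\ref{lem:realtosimplicial}, the procedure of
Proposition~\ref{prop:certificate} with $H=\Gamma$ and $U=\emptyset$ terminates
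if and only if $\Gamma$ is rigid. Suppose now that the generation problem is
solvable in the $P_i$. The redundant vertices are those of valence one in the
quotient graph whose edge group is the whole of the conjugate of $P_i$, so they
can be recognised.

It remains to certify that $\Gamma$ is not rigid when this is so. A trivial
maximal splitting dominates every splitting, by Lemma~\ref{lem:crossing} and
(M1). So in this case a maximal splitting is non-trivial, and collapses to a
non-trivial one-edge splitting of finite type. An HNN extension is visibly
non-trivial. For a non-trivial amalgam $A*_CA'$ we must certify that $A\ne C$,
and likewise for $A'$.

If $C$ is finite or loxodromic, we exhibit an element of $A$ outside $C$. If $A$
is non-elementary, we use Lemma~\ref{lem:type}. In the remaining case $C$ is
infinite and parabolic, and $A$ lies in a conjugate $P$ of some $P_i$. Since $A$
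fixes only one vertex and $P$ is elliptic, $A=P$. The generation problem then
certifies that $C\ne A$. So we search for a one-edge splitting together with
certificates of these kinds.
\end{proof}

\subsection{\texorpdfstring{$\Zmax$}{Zmax} edge groups}\label{sec:zmax}

In this subsection ``loxodromic'' refers to the original peripheral structure,
before $\cH$ was absorbed into it. Let $\cA$ consist of the finite subgroups and
the groups in $\cL^+$, and let $\Zmax$ be the set of maximal members of $\cL^+$.
Following~\cite{dg11}, a \emph{$\Zmax$-JSJ decomposition} is a $\Zmax$-splitting
that is universally elliptic over $\cA$ and dominates every other such
splitting. We obtain it by the folds used in~\cite{dg11,barrett}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Run the algorithm of part (2) for $\cA$, replacing the test by one that rejects
every finite or parabolic subgroup. This errs only on edges with finite
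stabiliser. By one-endedness these lie outside the minimal subtree, so
collapsing them does not change the elliptic subgroups. We obtain a JSJ
decomposition over $\cA$ with edge groups in $\cL^+$.

Each $C\in\cL^+$ lies with finite index in a unique $\widehat C\in\Zmax$, which
we can compute. Indeed, the search in Lemma~\ref{lem:removeH}, applied to a
cyclic subgroup of finite index in $C$, finds the maximal loxodromic subgroup
containing $C$. The group $\widehat C$ is the centraliser in it of an infinite
cyclic normal subgroup.

Suppose that $\Gamma_e\ne\widehat\Gamma_e$ for some edge $e$. The group
$\widehat\Gamma_e$ fixes a vertex, and $\Gamma_e$ fixes the path from that
vertex through $e$. The first edge $f=vw$ of this path that is not fixed by
$\widehat\Gamma_e$ satisfies $\Gamma_f\ne\widehat\Gamma_f\le\Gamma_v$. Find an
edge with this property. In the graph of groups, replace $\Gamma_f$ by
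$\widehat\Gamma_f$ and $\Gamma_w$ by $\Gamma_w*_{\Gamma_f}\widehat\Gamma_f$.
This gives a new splitting of $\Gamma$ on the same graph. It is still
universally elliptic, and has one fewer edge group outside $\Zmax$.

If the old tree dominates a $\Zmax$-splitting $T'$, then so does the new one.
For $\Gamma_f$ fixes the segment of $T'$ between the images of $v$ and $w$, and
every edge of that segment has stabiliser $\widehat\Gamma_f$. So
$\widehat\Gamma_f$ fixes the image of $w$. After finitely many folds we reach a
$\Zmax$-JSJ decomposition.
\end{proof}

\section{Undecidability}\label{sec:undecidable}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
(1) Let $\Gamma=P*\langle s\rangle$. Given $w\in P$, let $\cH=\{H\}$, where $H$
is generated by the elements $s^jws^{-j}$ for $0\le j\le3$.

Suppose that $w\ne1$. Then $H\cap sHs^{-1}$ contains a free product of three
non-trivial cyclic groups and is non-elementary. It therefore fixes a unique
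vertex in any splitting relative to $\cP\cup\cH$. This is the fixed vertex of
both $H$ and $sHs^{-1}$, so $s$ fixes it. Hence $\Gamma$ is generated by
elliptic elements, and the graph of a JSJ decomposition is a tree. If instead
$w=1$, then a JSJ decomposition dominates the HNN extension of $P$ over the
trivial group. Its vertex groups die under the surjection $\Gamma\to\Z$ that
kills $P$, so its graph is not a tree. The graph thus reveals whether $w=1$.

(2) Let $c_1,\dots,c_r$ be distinct non-trivial elements of $P$, generating a
subgroup $C$. Define
\[
\Gamma=\bigl(P*\langle t\mid t^{13}\rangle\bigr)\big/
\langle\!\langle(c_1t)^{13},\dots,(c_rt)^{13}\rangle\!\rangle .
\]
Two consecutive full syllables of a relator or its inverse determine the cyclic
word and the position in it, up to its period. So pieces have at most $3$
syllables, while relators have $26$, and the condition $C'(1/6)$ holds over the
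free product. By~\cite[\S V.9]{ls}, $P$ embeds in $\Gamma$, we have $t\notin P$,
and Dehn's algorithm solves the word problem, uniformly in the $c_i$. Dehn's
algorithm also gives a linear relative isoperimetric inequality, so $\Gamma$ is
hyperbolic relative to $P$~\cite{osin}.

Let $A$ be the group obtained by the same construction from $C$ in place of $P$.
Then $\Gamma=P*_CA$ with $A\ne C$. By Serre's lemma, $A$ is elliptic in every
tree in which $P$ is elliptic. It follows that $\Gamma$ is rigid if and only if
$C=P$, which proves the first claim.

If $C\in\cA$ then $C\ne P$, and the amalgam is a non-trivial universally
elliptic $\cA$-splitting. So every JSJ decomposition over $\cA$ is non-trivial.
If $C\notin\cA$ then every $\cA$-splitting is trivial, since $C$ fixes the
segment between a fixed point of $P$ and a fixed point of $A$. Now the statement
that $C\in\cA$ can be verified in finite time when true, by finding a
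multiplication table or finitely many cosets of a cyclic subgroup that cover
$C$. So can the statement that a given splitting is trivial, by expressing the
generators of $\Gamma$ in those of a vertex group. Given a JSJ decomposition
over $\cA$, exactly one of these searches succeeds. This decides whether
$C\in\cA$.

(3) McCool~\cite{mccool} constructed a finitely presented group $P_0$ with
solvable word problem and unsolvable order problem. In it one cannot decide
whether an element has finite order. Let $P=P_0\times\Z^3$. In any action of $P$
on a tree with virtually cyclic edge groups, $\Z^3$ fixes a unique vertex, and
so $P$ fixes this vertex too.

Fix $1\ne z\in\Z^3$. For $1\ne g\in P_0$ form the group $\Gamma$ of part (2)
with $C=\langle g,z\rangle\cong\langle g\rangle\times\Z$. All splittings of
$\Gamma$ over virtually cyclic subgroups are relative to $P$. Since $C$ is
infinite, part (2) shows that $\Gamma$ is one-ended. It also shows that $\Gamma$
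splits over a virtually cyclic subgroup if and only if $C$ is virtually cyclic,
that is, if and only if $g$ has finite order. As in part (2), a JSJ
decomposition over virtually cyclic subgroups would decide this.
\end{proof}

The generation problem is unsolvable in a direct product of two free groups of
rank six~\cite[\S IV.4]{ls}. So there are relatively hyperbolic groups for which
the JSJ decomposition over elementary subgroups can be computed, although no
algorithm decides whether it is trivial.

\end{document}
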